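\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\bfseries The Number and the Root Statistics of Integer Polynomials of Small Weil Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

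\begin{document}
\maketitle

\begin{abstract}
The number of integer polynomials of degree less than $n$ and Mahler measure at most $T$ is expected to be close to the volume of the corresponding star body. This was known for $T$ superexponential in $n$. We prove it for $T\ge n^2(\log n)^C$. We also prove a weighted version for $T\ge\sqrt n(\log n)^C$, a range which is optimal up to the logarithm. The same results hold for monic polynomials, with or without constant term $\pm1$. Consequently the asymptotic formulas for the number of algebraic numbers, integers and units of degree $d$ remain valid as $d\to\infty$, down to logarithmic height $(2+o(1))(\log d)/d$. In both ranges the roots of a random integer polynomial converge locally to the Pfaffian and determinantal processes which Sinclair and Yattselev found for real polynomials. The proofs write negative powers of Mahler measure as mixtures of Gaussians, and study the resulting random lattices.
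\end{abstract}

\tableofcontents

\section{Introduction}

There are finitely many algebraic numbers of given degree and bounded Weil height, and it is an old problem to say how many. Since the height of a number of degree $d$ is the $d$th root of the Mahler measure of its minimal polynomial, this is a question about lattice points in a star body. In 2001 Chern and Vaaler computed the volume of that body \cite{CV}. From their work came asymptotic formulas, for fixed degree and large height, for algebraic numbers (Masser and Vaaler \cite{MV}), algebraic integers (Barroero \cite{Ba}) and units (Grizzard and Gunther \cite{GG}).

Much of the interest in heights lies in the opposite regime, where the degree $d$ is large and the height $H$ is small. This is the setting of Lehmer's problem \cite{Le} and of Bilu's equidistribution theorem \cite{Bi}, and far less is known about counting there. The H\"older continuity of Mahler measure \cite[Theorem 4]{CV} shows that volume gives the right count when $H/d^2\to\infty$. Grizzard and Gunther made the error terms for fixed degree explicit, and their bounds are effective when $H$ is exponential in $d$. They proposed as a ``gold standard'' results that hold whenever $\min\{d,H\}\to\infty$. For fixed $H>1$, the work of Dubickas and Konyagin \cite{DK} and of Dubickas \cite{Du} determines the logarithm of the count, which is asymptotic to $d^2\log H$.

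A second question is where the conjugates of such numbers lie. For fixed degree and large height, their statistics are those of a polynomial with continuously distributed coefficients; see \cite{CH,GKZ} for results of this kind for other heights. Sinclair and Yattselev \cite{SY} took a real polynomial uniformly from the star body of Chern and Vaaler, and found the local limits of its roots as the degree grows. One of their stated motivations was that these limits might suggest the behavior of integer polynomials of small Mahler measure.

We answer both questions when the Mahler measure is as small as a power of the degree, so that $H\to1$. The difficulty is that the star body is far from convex. It has exponentially long, thin tentacles, and one must show that they do not hold more than their share of lattice points. We write $M(f)^{-s}$ as a mixture of Gaussians $\exp(-\pi\int|f|^2\dd\gamma)$, indexed by measures $\gamma$ on the unit circle. Each $\gamma$ makes the integer polynomials into a Euclidean lattice on which multiplication by $z$ is an isometry. This symmetry ties every significant discrepancy between a Gaussian sum and its integral to the multiples of some integer polynomial $Q$. The contribution of $Q$ can then be integrated over $\gamma$, because Mahler measure is multiplicative.

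Several tools are borrowed. The mixing measure is the infinite-dimensional Lebesgue measure of Tsilevich, Vershik and Yor \cite{TVY}, and geometric means of ellipsoids were studied in general in \cite{KKYY}. We use the canonical filtration of Stuhler and Grayson \cite{St,Gr}, the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}, and the smoothing of a discrete Gaussian by noise \cite{Re}. Lattices of integer polynomials with weighted norms are also central to the work of Smith \cite{Sm}.

\subsection{Mahler Measure and Star Bodies}

Let $m$ be normalized arc length on the unit circle $\T$. If $\log|f|$ is integrable on $\T$, set
\[
M(f)=\exp\int\log|f|\dd m,
\]
and set $M(0)=0$. Write $\cP_j$ and $L_j$ for the real and the integer polynomials of degree less than $j$, and $v_j$ for the volume of $\{f\in\cP_j:M(f)\le1\}$. By \cite[Corollary 2]{CV},
\[
v_j=2^jj^J\prod_{i=1}^J\frac{(2i)^{j-1-2i}}{(2i+1)^{j-2i}},\qquad J=\lfloor j/2\rfloor-1.
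\]
We need only the following consequences, which come from Wallis' product:
\begin{equation}\label{vol}
v_{j+1}/v_j\asymp j^{-1/2},\qquad v_j^{1/j}\asymp j^{-1/2}.
\end{equation}
In particular the volume $v_nT^n$ of $\{M\le T\}$ reaches $1$ when $T\asymp\sqrt n$.

We also use one known upper bound. For large $d$ and $T\ge1.33$, fewer than $T^{d(1+16\log\log d/\log d)}$ integer polynomials of degree $d$ have $M\le T$ \cite{DK}. For bounded $d$ we use instead that the coefficients are at most $2^dT$. Thus, for $T\ge1$, at most $(CT^2)^{r+1}$ elements of $L_{r+1}$ have $M\le T$. Summing dyadically gives
\begin{equation}\label{zeta}
\sum_{0\ne Q\in L_{r+1}}M(Q)^{-k}\le C^{r+1}\qquad\text{for }k\ge3(r+1).
\end{equation}

\subsection{The Mahler Ensemble and Its Scaling Limits}\label{sec:frames}

The \emph{Mahler ensemble} is the uniform distribution on $\{f\in\cP_n:M(f)\le1\}$. By a \emph{frame} we mean one of the following choices of a domain $\Omega$ and maps $\phi_n$:
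\begin{itemize}
\item $\Omega=\C$ and $\phi_n(u)=\zeta(1+u/n)$, for a fixed $\zeta\in\T$;
\item $\Omega=\{0<|u|<1\}$ or $\Omega=\{|u|>1\}$, and $\phi_n(u)=u$.
\end{itemize}
For $f$ in the Mahler ensemble, the zeros of $f\circ\phi_n$ in $\Omega$ form a Pfaffian point process. In each frame its kernel, suitably normalized, converges locally uniformly \cite[Section 2, with $s=N+1=n$]{SY}. By Hadamard's inequality the $k$th correlation functions are locally bounded by $C^kk^{k/2}$. The zeros therefore converge in distribution, in the vague topology, to a process which we call the \emph{Mahler limit} of the frame.

For $\zeta\ne\pm1$ the Mahler limit is determinantal, with kernel
\[
\frac{\omega(u)\omega(v)}\pi\int_0^1x(1-x)e^{(u+\bar v)x}\dd x,\qquad\omega(u)=\min\{1,e^{-\re u}\}.
\]
In the other frames it is Pfaffian and has both real and non-real points.

\subsection{Notation}

Throughout, $\cF=p_0+L_n$, where
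\[
p_0\in\{0,\ z^n,\ z^n+z^{-1},\ z^n-z^{-1}\}.
\]
The first two families consist of all integer polynomials of degree less than $n$, and of the monic ones of degree $n$. After multiplication by $z$, the last two consist of the monic integer polynomials of degree $n+1$ with constant term $\pm1$. We call $g\in\cF$ \emph{minimal} if the corresponding polynomial has the largest degree allowed in its family and is irreducible in $\Z[z]$.

We always assume that $n$ is large. The letters $c,C$ denote positive absolute constants which may change from line to line. They, and the implied constants, do not depend on the constant $C_0$ below, which is chosen last. We put
\[
R=\frac T{\sqrt n},\qquad \delta=n^{-1/6}+R^{-1/4},\qquad X=\frac T{\log^2T},\qquad t=10(\log n+2).
\]

\section{Main Results}

There is an absolute constant $C_0$ for which the following statements hold for each of the four families $\cF$.

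\subsection{The Number of Polynomials}

\begin{thm}\label{thm:count}
Uniformly for $T\ge n^2(\log n)^{C_0}$,
\[
\#\{g\in\cF:M(g)\le T\}=v_nT^n\Big(1+O\Big(\frac1{\log n}\Big)\Big).
\]
The same formula holds if only minimal $g$ are counted.
\end{thm}

\begin{cor}\label{cor:heights}
Let $d\to\infty$ and suppose $H^d\ge d^2(\log d)^{C_0+1}$. The numbers of algebraic numbers, algebraic integers and algebraic units of degree $d$ and multiplicative Weil height at most $H$ are asymptotic to
\[
\tfrac12d\,v_{d+1}H^{d(d+1)},\qquad d\,v_dH^{d^2},\qquad 2d\,v_{d-1}H^{d(d-1)},
\]
respectively, uniformly in $H$.
\end{cor}

In particular the formulas of \cite{MV,Ba,GG} hold whenever $\min\{d,H\}\to\infty$. They also hold for each fixed $H>1$ as $d\to\infty$.

\subsection{The Threshold}

Almost all the polynomials counted in Theorem~\ref{thm:count} have $M(g)=T(1-O(1/n))$. The weight $M^{-n}$ spreads the volume evenly over the values of $\log M$, and for real polynomials it does not affect the law of the roots. With this weight we reach the point where the star body ceases to have large volume.

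\begin{thm}\label{thm:weighted}
Uniformly for $T\ge\sqrt n(\log n)^{C_0}$ and $T\le T'\le2T$,
\[
\sum_{g\in\cF,\ T<M(g)\le T'}M(g)^{-n}=nv_n\Big(\log\frac{T'}T+O(\delta)\Big).
\]
The non-minimal $g$ contribute $O\big(nv_n(R^{-1}+2^{-n})\big)$.
\end{thm}

The exponent $1/2$ is best possible. Indeed, if $1\le T\le c\sqrt n$, a single integer constant in $(T,2T]$ contributes at least $(2T)^{-n}$, which by \eqref{vol} is exponentially larger than $nv_n$.

\subsection{Local Statistics of the Roots}

\begin{thm}\label{thm:roots}
Let $T=T(n)$, and choose $g\in\cF$ at random in one of two ways:
\begin{itemize}
\item[(a)] uniformly from $\{M\le T\}$, where $T\ge n^2(\log n)^{C_0}$;
\item[(b)] from $\{T<M\le2T\}$ with probability proportional to $M(g)^{-n}$, where $T\ge\sqrt n(\log n)^{C_0}$.
\end{itemize}
Then, in every frame, the zeros of $g\circ\phi_n$ in $\Omega$ converge in distribution to the Mahler limit.
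\end{thm}

In both cases $g$ is minimal with probability tending to $1$. So the processes of \cite{SY} describe the Galois conjugates of a random algebraic number, integer or unit of degree $d$, down to logarithmic height $(\frac12+o(1))(\log d)/d$.

\begin{rem}
We do not know whether the unweighted formula of Theorem~\ref{thm:count} holds in the whole range of Theorem~\ref{thm:weighted}. Bounded $T$, the range of Lehmer's problem, lies below the threshold and is not addressed here. We have not optimized $C_0$ or the error terms.
\end{rem}

\section{A Mixture of Gaussians}

For a finite measure $\gamma$ on $\T$ put $\|f\|_\gamma^2=\int|f|^2\dd\gamma$. Let $\Gamma_s$ be the gamma random measure on $\T$. Its masses on disjoint sets are independent, and $\pi\Gamma_s(I)$ has the standard gamma distribution of shape $s\,m(I)/2$. It is almost surely finite and of full support. Campbell's formula gives
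\begin{equation}\label{laplace}
\E\exp\Big(-\pi\int\varphi\dd\Gamma_s\Big)=\exp\Big(-\frac s2\int\log(1+\varphi)\dd m\Big)
\end{equation}
whenever $\varphi>-1$ almost everywhere and $\log(1+\varphi)$ is integrable. As in \cite{TVY}, let $\cL_s$ be the $\sigma$-finite measure with density $e^{\pi\gamma(\T)}$ with respect to the law of $\Gamma_s$. Taking $\varphi=|f|^2-1$, we obtain
\begin{equation}\label{mixture}
M(f)^{-s}=\int e^{-\pi\|f\|_\gamma^2}\dd\cL_s(\gamma).
\end{equation}
Hence
\[
\dd P_f^s(\gamma)=M(f)^se^{-\pi\|f\|_\gamma^2}\dd\cL_s(\gamma)
\]
is a probability measure. Comparing Laplace transforms by \eqref{laplace} and \eqref{mixture} shows that it is the law of $|f|^{-2}\Gamma_s$. Since $\Gamma_{s+s'}$ is a sum of independent copies of $\Gamma_s$ and $\Gamma_{s'}$, these random measures can be coupled to increase with $s$.

Let $\mu$ be counting measure on $\cF\setminus\{0\}$ and $\nu$ Lebesgue measure on $\cP_n$, each weighted by $M^{-n}$. Under $\nu$, the variable $\log M(f)$ has constant density $nv_n$ and is independent of the direction $f/M(f)$. The direction has the same law as in the Mahler ensemble.

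Let $\bar\mu$ be the product of counting measure on $\cF$ with $\cL_n$, and $\bar\nu$ the product of Lebesgue measure on $\cP_n$ with $\cL_n$, each weighted by $e^{-\pi\|f\|_\gamma^2}$. Away from $f=0$ their first marginals are $\mu$ and $\nu$, and $\gamma$ has conditional law $P_f^n$. Given $\gamma$, the polynomial is a discrete Gaussian under $\bar\mu$ and a continuous one under $\bar\nu$.

Call $f$ \emph{admissible} if it is a non-zero real combination of $z^{-1},1,\dots,z^n$. The next two propositions are uniform over all admissible $f$, including those in the tentacles. The first says that $\gamma$ nearly determines $M(f)$.

\begin{prop}\label{prop:S}
There is a function $S(\gamma)$ with $S(a^{-2}\gamma)=S(\gamma)+\log a$ for $a>0$, such that for admissible $f$ and $x\ge n^{-1/6}$,
\[
P_f^n\big(|S-\log M(f)|\ge x\big)\le Cn^{-1/2}x^{-2}.
\]
\end{prop}

\begin{prop}\label{prop:E}
For $T\ge\sqrt n$ there is a set $E_T$ of measures with the following properties.
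\begin{itemize}
\item[(i)] If $\gamma'\le\gamma\in E_T$, then $\gamma'\in E_T$.
\item[(ii)] $P_f^s(E_T)\ge1-C/T$ for $s\le11n$ and admissible $f$ with $M(f)\ge T$.
\item[(iii)] $\cL_s(E_T)\le X^{-s}$ for $s\ge n$.
\item[(iv)] For a real polynomial $Q\ne0$ and integers $s\ge n$ and $1\le k<s$,
\[
\int_{E_T}\frac{\dd\cL_s(\gamma)}{\det(QL_k)}\le s\,v_kX^{k-s}M(Q)^{-k},
\]
where $\det$ is covolume with respect to $\|\cdot\|_\gamma$.
\end{itemize}
\end{prop}

\section{A Family of Lattices}

Fix $\gamma$ of full support and $\lambda>0$. For a sublattice $U\subseteq L_j$ of any rank, set
\[
\deg_\lambda U=-\log\det U-\rk U\log\lambda,\qquad\deg_\lambda\{0\}=0.
\]
Call $U$ \emph{$\lambda$-dense} if $\deg_\lambda U'\le\deg_\lambda U$ for all $U'\subseteq U$. Equivalently, each torsion-free quotient of $U$ of rank $k$ has covolume at most $\lambda^{-k}$ in the quotient norm. Put
\[
h_j=h_j(\lambda)=\max_{U\subseteq L_j}\deg_\lambda U.
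\]

\subsection{Algebraic Properties of the Lattices}

\begin{prop}\label{prop:alg}
There is a largest sublattice $U_j\subseteq L_j$ with $\deg_\lambda U_j=h_j$. It is primitive and $\lambda$-dense. Write $r_j=r_j(\lambda)=j-\rk U_j$.
\begin{itemize}
\item[(i)] $r_j$ is non-decreasing in $\lambda$ and in $\gamma$.
\item[(ii)] $h_j$ is non-decreasing and convex in $j$.
\item[(iii)] If $U_j\ne0$, then $U_{j+1}\ne0$ and $r_{j+1}\le r_j$. If moreover $r_{j+1}=r_j$, then $U_j=QL_{j-r_j}$ for some $Q\in\Z[z]$ of degree at most $r_j$.
\end{itemize}
\end{prop}

Note that $L_n$ is $\lambda$-dense exactly when $r_n(\lambda)=0$.

\subsection{Gaussian Sums over the Lattices}

The reverse Minkowski theorem \cite[Theorem 1.2]{RS} states that if every sublattice of a lattice $L$ of rank at most $n$ has covolume at least $1$, then $\sum_{y\in L}e^{-\pi t^2\|y\|^2}\le3/2$. Write $\Theta(\gamma)=\sum_{g\in L_n}e^{-\pi\|g\|_\gamma^2}$.

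\begin{prop}\label{prop:theta}
\textup{(i)} Let $U\subseteq L_n$ be $\lambda$-dense of rank $k$, and let $\tau\ge t/\lambda$. For $x$ in the real span of $U$,
\[
\Big|\tau^{-k}\det U\sum_{y\in U+x}e^{-\pi\|y\|_\gamma^2/\tau^2}-1\Big|\le2^{-(\tau\lambda/t)^2}.
\]
\textup{(ii)} For $\lambda\ge t$ and $\Lambda>0$,
\[
\Theta\le3\,(t\lambda/\Lambda)^{r_n(\lambda)}\Lambda^ne^{h_n(\Lambda)}.
\]
\end{prop}

Thus sums are close to integrals when $L_n$ is dense. The main step of the paper is to show that the other measures $\gamma$ carry little mass, even when mass is computed by summing over lattice points.

\begin{thm}\label{thm:dense}
There is an absolute constant $C_1$ with the following property. Let $T\ge\sqrt n$, $B=(\log T)^{C_1}$ and $\Lambda=X/(B\sqrt n)$. If $t\le\lambda\le\Lambda/t$ and $W\subseteq\{T\le M\le2T\}$ is a Borel set, then
\[
\bar\mu\big(f\in W;\ \gamma\notin E_T\text{ or }r_n(\lambda)>0\big)\le\frac{C\mu(W)}T+Cnv_n\Big(\frac{t\lambda}\Lambda+2^{-n}\Big).
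\]
The same holds with $\bar\nu,\nu$ in place of $\bar\mu,\mu$.
\end{thm}

\section{Proofs}

\subsection{Proofs of Propositions~\ref{prop:S} \& \ref{prop:E}}

By reflecting roots in $\T$, and adding roots at $0$ if necessary, we can write an admissible $f$ as
\begin{equation}\label{reflect}
|f(z)|=M(f)\prod_{i=1}^{n+1}|z-\alpha_i|\quad(z\in\T),\qquad|\alpha_i|\le1.
\end{equation}
For $F=a\prod_i|z-\alpha_i|$ with at most $n+2$ factors, and $0<\epsilon\le1/2$, put $F_\epsilon=a\prod_i\max\{|z-\alpha_i|,\epsilon\}$. Then $u=\log(F_\epsilon/F)$ is non-negative and $\int u\dd m\le Cn\epsilon$.

\begin{lemma}\label{lem:TV}
For $s\le11n$, the total variation distance between $P_F^s$ and $P_{F_\epsilon}^s$ is at most $Cn\sqrt\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{mixture}, the Hellinger affinity of the two measures is
\[
\rho=\exp\Big(-\frac s2\int\log\cosh u\dd m\Big)\ge e^{-Cn^2\epsilon}.
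\]
Their distance is at most $\sqrt{1-\rho^2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:S}]
Divide $\T$ into $q=\lceil n^{3/2}\rceil$ equal arcs $I_j$, and set
\[
S(\gamma)=-\frac1{2q}\sum_j\big(\log\gamma(I_j)-\E\log\Gamma_n(I_j)\big).
\]
The logarithm of a gamma variable of shape $a\le1$ has variance $O(a^{-2})$. So $S(\Gamma_n)$ has mean $0$ and variance $O(q/n^2)=O(n^{-1/2})$.

Let $F=|f|$ as in \eqref{reflect}, let $\epsilon=n^{-4}e^{-x}$, and let $\gamma=F_\epsilon^{-2}\Gamma_n$. The ratio $\gamma(I_j)/\Gamma_n(I_j)$ lies between the extreme values of $F_\epsilon^{-2}$ on $I_j$. The total variation of $\log F_\epsilon$ around $\T$ is at most $2(n+1)\log(2/\epsilon)$. Hence
\[
|S(\gamma)-S(\Gamma_n)-\log M(f)|\le Cn^{-1/2}(\log n+x)+Cn\epsilon\le x/2.
\]
Chebyshev's inequality gives the claim under $P^n_{F_\epsilon}$. By Lemma~\ref{lem:TV}, passing to $P_f^n$ costs $Cn^{-1}e^{-x/2}\le Cn^{-1/2}x^{-2}$.
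\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:E}]
Divide $\T$ into $q=\lceil n\log T\rceil$ equal arcs and let $\epsilon=T^{-6}$. To each multiset $\{I_1,\dots,I_{n+2}\}$ of arcs attach the function
\[
w(z)=\frac T2\prod_i\max\{\dist(z,I_i),\epsilon\}.
\]
There are at most $\binom{q+n+1}{n+2}\le(C\log T)^{n+2}$ such functions. Define
\[
E_T=\bigcup_w\{\gamma:\pi\|w\|_\gamma^2\le n\log T\}.
\]
Property (i) is clear.

For (ii), use \eqref{reflect} to form the monic polynomial $z\prod(z-\alpha_i)-\prod(1-\bar\alpha_iz)$. Its first term is strictly smaller in modulus than the second for $|z|<1$, and strictly larger for $|z|>1$. So its $n+2$ roots $\zeta_i$ lie on $\T$. There the two terms have equal modulus, whence
\[
|f|\ge F:=\frac T2\prod_i|z-\zeta_i|\qquad\text{on }\T.
\]
Choosing $I_i\ni\zeta_i$ gives $w\le F_\epsilon$. Under $P^s_{F_\epsilon}$ we then have $\pi\|w\|_\gamma^2\le\pi\Gamma_s(\T)$, and this exceeds $n\log T$ with probability at most $2^{s/2}T^{-n/2}\le1/T$. By (i) and Lemma~\ref{lem:TV},
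\[
P_f^s(E_T)\ge P_F^s(E_T)\ge1-T^{-1}-CnT^{-3}\ge1-C/T.
\]

For (iii), let $I$ be one of the arcs and $\zeta\in I$. Consider the difference
\[
\log\max\{\dist(z,I),\epsilon\}-\log|z-\zeta|.
\]
It is at least $-4\pi/(q|z-\zeta|)$ where $|z-\zeta|\ge4\pi/q$, and at least $\log\epsilon$ elsewhere. Its integral is thus at least $-Cq^{-1}\log(q/\epsilon)\ge-C/n$. Therefore $M(w)\ge cT$. By \eqref{mixture},
\[
\cL_s\big(\pi\|w\|_\gamma^2\le n\log T\big)\le e^n\int e^{-\pi\|w\|_\gamma^2/\log T}\dd\cL_s\le e^n\big(C\sqrt{\log T}/T\big)^s.
\]
Summing over $w$ gives (iii).

Finally, $1/\det(QL_k)=\int_{\cP_k}e^{-\pi\|Qf\|_\gamma^2}\dd f$. By \eqref{mixture} and (iii), the integral in (iv) is at most
\[
\int_{\cP_k}\max\{X,M(Q)M(f)\}^{-s}\dd f=\frac s{s-k}\,v_kX^{k-s}M(Q)^{-k}.\qedhere
\]
\end{proof}

\subsection{Proofs of Propositions~\ref{prop:alg} \& \ref{prop:theta}}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
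Covolumes of sublattices are lengths of vectors in exterior powers of $L_j$, so the maximum $h_j$ is attained. Maximizers are clearly primitive and dense. We use the standard inequality \cite{St,Gr}
\begin{equation}\label{super}
\deg_\lambda(U+U')+\deg_\lambda(U\cap U')\ge\deg_\lambda U+\deg_\lambda U'.
\end{equation}
It shows that the sum of a maximizer and a dense sublattice is a maximizer. Hence there is a largest maximizer $U_j$, and it contains every dense sublattice of $L_j$.

Quotient norms decrease with $\gamma$. So a dense lattice stays dense when $\gamma$ or $\lambda$ decreases, which gives (i).

Multiplication by $z$ is an isometry. We have $U_j+zU_j\subseteq L_{j+1}$ and $U_j\cap zU_j\subseteq zL_{j-1}$, so \eqref{super} gives $h_{j+1}+h_{j-1}\ge2h_j$. Monotonicity is obvious, and (ii) follows.

Both $U_j$ and $zU_j$ are dense, so $U_j+zU_j\subseteq U_{j+1}$. Let $V$ be the rational span of $U_j$, of dimension $k\ge1$. Comparing degrees shows that $\dim(V+zV)\ge k+1$. Thus $r_{j+1}\le r_j$, and equality forces $\dim(V+zV)=k+1$.

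We claim that in this case $V=Q\,\Q[z]_{<k}$ for some $Q$, where the subscript bounds the degree. This is clear for $k=1$. For $k\ge2$ the space $V'=\{f\in V:zf\in V\}$ has dimension $k-1$. The subspace $V'+zV'$ of $V$ has dimension at least $k$, so it equals $V$. The claim follows by induction applied to $V'$. Taking $Q$ primitive in $\Z[z]$, Gauss's lemma gives $U_j=QL_k$, and $\deg Q\le j-k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:theta}]
Primitive sublattices of the dual $U^*$ are dual to quotients of $U$. So the reverse Minkowski theorem applies to $\lambda^{-1}U^*$, and
\[
\sum_{0\ne y\in U^*}e^{-\pi t^2\|y\|^2/\lambda^2}\le\frac12.
\]
Raise each term to the power $(\tau\lambda/t)^2\ge1$ and apply Poisson summation. This gives (i).

For (ii), let $U=U_n$ and $r=r_n(\lambda)$. Let $L'$ be the projection of $L_n$ to the orthogonal complement of $U$. Applying (i) to each coset of $U$ gives
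\[
\Theta\le\frac3{2\det U}\sum_{y\in L'}e^{-\pi\|y\|^2}.
\]
By the maximality of $\deg_\lambda U$, the reverse Minkowski theorem applies to $\lambda L'$. Poisson summation shows that $\tau^{-r}\sum_{y\in L'}e^{-\pi\|y\|^2/\tau^2}$ is non-increasing in $\tau$. Comparing $\tau=1$ with $\tau=1/(t\lambda)$, we find that the sum over $L'$ is at most $\frac32(t\lambda)^r$. Finally, $1/\det U\le\Lambda^{n-r}e^{h_n(\Lambda)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dense}}

In this proof $h_j$ and $r_j$ refer to the parameter $\Lambda$ unless another is shown. By Poisson summation, $\Theta$ dominates both $\sum_{g\in\cF}e^{-\pi\|g\|_\gamma^2}$ and $\int_{\cP_n}e^{-\pi\|f\|_\gamma^2}\dd f$. Hence, for a set $\cB$ of measures and $s\ge n$,
\begin{equation}\label{unfold}
\int_WP_f^s(\cB)\dd\mu(f)\le(2T)^{s-n}\int_\cB\Theta\dd\cL_s,
\end{equation}
and likewise for $\nu$. This is all we use about $\mu$ and $\nu$. Put $j_0=\lceil n/2\rceil$ and
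\begin{align*}
\cB_0&=\{\gamma\in E_T:r_{j_0}>n/100\},\\
\cB_\ell&=\{\gamma\in E_T\setminus\cB_0:r_n(\lambda)>0,\ r_{n-\ell}=\ell\},\qquad1\le\ell\le n/100.
\end{align*}
On $E_T\setminus\cB_0$ we have $U_{j_0}\ne0$, so $r_j$ is non-increasing for $j\ge j_0$.

Proposition~\ref{prop:E}(iv) requires $s$ to exceed the rank of the lattice, while each unit increase in $s$ costs a factor $2T/X$. The first lemma lets us increase $s$ only as far as is needed.

\begin{lemma}\label{lem:stop}
For $f\in W$,
\[
P_f^n\big(\gamma\notin E_T\text{ or }r_n(\lambda)>0\big)\le\frac CT+P_f^{11n}(\cB_0)+\sum_{\ell\ge1}P_f^{n+3\ell}(\cB_\ell).
\]
\end{lemma}

\begin{proof}
Couple measures $\gamma_s$ with laws $P_f^s$ so that they increase with $s$. Outside an event of probability at most $C/T+P_f^{11n}(\cB_0)$, we have $\gamma_{11n}\in E_T\setminus\cB_0$. By Propositions \ref{prop:E}(i) and \ref{prop:alg}(i), the same is then true of every $\gamma_s$ with $s\le11n$.

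Suppose in addition that $r_n(\lambda)>0$ for $\gamma_n$, and hence for all $\gamma_s$ with $s\ge n$. For $0\le\ell\le n/10$, let $\rho(\ell)$ be the value of $r_{n-\ell}$ for $\gamma_{n+3\ell}$. This sequence is non-decreasing and bounded by $n/100$, and $\rho(0)\ge1$ because $\Lambda\ge\lambda$. The least $\ell$ with $\rho(\ell)\le\ell$ therefore satisfies $\ell\ge1$ and $\rho(\ell)\ge\rho(\ell-1)\ge\ell$. So $\gamma_{n+3\ell}\in\cB_\ell$.
\end{proof}

\begin{lemma}\label{lem:B0}
If $C_1$ is large, then $\int_WP_f^{11n}(\cB_0)\dd\mu\le2^{-n}v_n$.
\end{lemma}

\begin{proof}
Let $h^*=h_{2n}(B\Lambda)$. For $j\le2n$ we have $h_j\le h^*+(j-r_j)\log B$. Write $n$ as a convex combination of $j_0$ and $2n$; the weight of $j_0$ is at least $1/2$. On $\cB_0$, convexity gives $h_n\le h^*+(n-n/200)\log B$. Since $B\Lambda=X/\sqrt n$ and $t\lambda\le\Lambda$, Proposition~\ref{prop:theta}(ii) gives
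\[
\Theta\le3(X/\sqrt n)^nB^{-n/200}e^{h^*}\qquad\text{on }\cB_0.
\]

Now work with the parameter $B\Lambda$. If $U_{2n}=0$, then $h^*=0$. Otherwise, for $j\ge2n$, the numbers $r_j(B\Lambda)$ are non-increasing and less than $2n$. So $r_j(B\Lambda)=r_{j+1}(B\Lambda)$ for some $j\in[8n,10n]$. By Proposition~\ref{prop:alg},
\[
e^{h^*}\le e^{h_j(B\Lambda)}=\frac{(\sqrt n/X)^k}{\det(QL_k)}
\]
for some non-zero $Q\in L_{2n}$ and some $k$ with $6n<k\le10n$. Sum over all such $Q$ and $k$, using Proposition~\ref{prop:E}, \eqref{vol} and \eqref{zeta}. We obtain
\[
\int_{E_T}e^{h^*}\dd\cL_{11n}\le X^{-11n}\Big(1+C^n\sum_{6n<k\le10n}v_kn^{k/2}\Big)\le C^nX^{-11n}.
\]
By \eqref{unfold}, the integral in the lemma is at most $(CB^{-1/200}\log^{20}T)^nn^{-n/2}$. In view of \eqref{vol}, this suffices.
\end{proof}

\begin{lemma}\label{lem:Bl}
For $\ell\ge1$,
\[
\int_WP_f^{n+3\ell}(\cB_\ell)\dd\mu\le nv_n\frac{t\lambda}\Lambda\big(CB^{-1/4}\log^6T\big)^\ell.
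\]
\end{lemma}

\begin{proof}
Let $\gamma\in\cB_\ell$. We find an index on each side of $n$ at which $U_j$ has the form $QL_k$.

The $\ell+2$ numbers $r_{n+\ell}\ge\dots\ge r_{n+2\ell+1}$ lie in $[0,\ell]$. So $r_{n+a}=r_{n+a+1}\le\ell$ for some $a\in[\ell,2\ell]$.

Next let $j=n-b$ be the largest index in $[j_0,n-\ell)$ with $r_j=r_{j+1}$. It exists, since otherwise $r_{j_0}\ge n-j_0$. The sequence decreases strictly from index $j+1$ to index $n-\ell$, so $r=r_{n-b}$ satisfies $r\ge b-1$. Hence $\ell\le r\le n/100$ and $b\le2r$.

The sequence $h_j-\frac54j\log B$ is convex, so
\begin{equation}\label{twosides}
e^{h_n}\le B^{-5a/4}e^{h_{n+a}}+B^{5b/4}e^{h_{n-b}}.
\end{equation}
By Proposition~\ref{prop:alg}(iii), each exponential on the right equals $\Lambda^{-k}/\det(QL_k)$. Here $\deg Q\le r$, where $r$ is the value of $r_j$ at that index, and $k=n+a-r$ or $k=n-b-r$ respectively.

Let $s=n+3\ell$. In both cases $n/2\le k<s$ and $k\ge3(r+1)$. Since $X/\Lambda=B\sqrt n$, Proposition~\ref{prop:E}(iv), \eqref{zeta} and \eqref{vol} give
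\[
\sum_{0\ne Q\in L_{r+1}}\int_{E_T}\frac{\Lambda^{n-k}\dd\cL_s}{\det(QL_k)}\le sC^{r+1}v_k(B\sqrt n)^{k-n}X^{-3\ell}\le nv_nC^{1+r+|k-n|}B^{k-n}X^{-3\ell}.
\]
Summing \eqref{twosides} over all possible $a$, $b$, $r$ and $Q$, we find
\begin{align*}
\int_{\cB_\ell}\Lambda^ne^{h_n}\dd\cL_s
&\le nv_nX^{-3\ell}\Big(\sum_{a=\ell}^{2\ell}\sum_{r=0}^\ell C^aB^{-a/4-r}+\sum_{r\ge\ell}\sum_{b=1}^{2r}C^rB^{b/4-r}\Big)\\
&\le nv_nX^{-3\ell}(CB^{-1/4})^\ell.
\end{align*}
On $\cB_\ell$, Proposition~\ref{prop:theta}(ii) gives $\Theta\le3(t\lambda/\Lambda)\Lambda^ne^{h_n}$. Now apply \eqref{unfold}.
\end{proof}

Integrate Lemma~\ref{lem:stop} over $W$ and insert Lemmas \ref{lem:B0} and \ref{lem:Bl}. The sum over $\ell$ is geometric, and Theorem~\ref{thm:dense} follows.\qed

\subsection{Proof of Theorem~\ref{thm:weighted}}

We first show that the shift $p_0$ is harmless. Let $p$ be the component of $p_0$ orthogonal to $\cP_n$ with respect to $\|\cdot\|_\gamma$, and set
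\[
\sigma(z)=\max\{|f(z)|:f\in\cP_n,\ \|f\|_\gamma=1\}.
\]

\begin{lemma}\label{lem:shift}
If $r_n(\lambda)=0$, then $\|p\|_\gamma\le2/\lambda$ and $|p(z)|\le(2+|z|+|z|^{-1})\sigma(z)/\lambda$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the monic orthogonal polynomial of degree $n-1$ for the real inner product $\re\int f\bar g\dd\gamma$. Then $\|\Phi\|_\gamma=\det L_n/\det L_{n-1}\le1/\lambda$. The map $f\mapsto f^*=z^{n-1}f(1/z)$ is an isometry of real Laurent polynomials. It preserves $\cP_n$ and exchanges $z^n$ with $z^{-1}$. By Szeg\H o's recursion, the component of $z^n$ orthogonal to $\cP_n$ is $z\Phi-a\Phi^*$, where $-1<a<1$, and its norm is $\sqrt{1-a^2}\,\|\Phi\|_\gamma$. That of $z^{-1}$ is therefore $z^{-1}\Phi^*-a\Phi$, with the same norm. Both bounds follow.
\end{proof}

Let $T_0=\sqrt n(\log n)^{C_2}$ with $C_2$ large. For $T\ge T_0$ take $\lambda=R^{1/2}$. Then $R^{1/8}\ge2t$ and $t\lambda/\Lambda\le R^{-1/4}$, so Theorem~\ref{thm:dense} applies. Proposition~\ref{prop:theta}(i) and Lemma~\ref{lem:shift} give
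\begin{equation}\label{fiber}
\sum_{g\in\cF}e^{-\pi\|g\|_\gamma^2}=(1+O(\delta))\int_{\cP_n}e^{-\pi\|f\|_\gamma^2}\dd f\qquad\text{if }r_n(\lambda)=0.
\end{equation}

\begin{lemma}\label{lem:upper}
For $T\ge T_0$ and $0\le u\le\log2$, we have $\mu(T\le M\le e^uT)\le nv_n(u+C\delta)$.
\end{lemma}

\begin{proof}
Let $W$ be this finite set, and let $J$ be the interval $[\log T,\log T+u]$ extended by $n^{-1/6}$ at each end. Theorem~\ref{thm:dense}, Proposition~\ref{prop:S} and \eqref{fiber} give
\[
(1-C\delta)\mu(W)-C\delta nv_n\le\bar\mu\big(r_n(\lambda)=0,\ S\in J\big)\le(1+C\delta)\,\bar\nu(S\in J).
\]
The law of $S-\log M(f)$ under $P_f^n$ depends only on the direction of $f$. Hence $\bar\nu(S\in J)=nv_n|J|$.
\end{proof}

Enlarging $C_2$, we may use this lemma for $T\ge T_0$ with $n$ replaced by any $j\in[n/2,n+2]$. Each non-zero $g\in L_j$ with $M(g)\le Y$ has a multiple $2^ig$ with measure in $[Y,2Y]$, where $0\le i\le\log_2(2Y)$. For these $j$ it follows that
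\begin{equation}\label{crude}
\#\{g\in L_j:M(g)\le Y\}\le(CY/\sqrt n)^j\log Y\qquad(Y\ge T_0).
\end{equation}
In particular, at most $(\log n)^{Cn}$ elements of $\cF$ have $M\le2T_0$.

From now on $T\ge\sqrt n(\log n)^{C_0}$. By taking $C_0$ large we make $R$ exceed any prescribed power of $\log T$. Put
\[
W=\{T<M\le T'\},\qquad\cG=\{\gamma\in E_T:r_n(\lambda)=0,\ \log T<S\le\log T'\}.
\]

\begin{lemma}\label{lem:compare}
The symmetric difference of $\{f\in W\}$ and $\{\gamma\in\cG\}$ has measure $O(\delta nv_n)$ under both $\bar\mu$ and $\bar\nu$.
\end{lemma}

\begin{proof}
We treat $\bar\mu$; the proof for $\bar\nu$ is the same, with volumes in place of counts. The pairs with $f\in W$, and with $\gamma\notin E_T$ or $r_n(\lambda)>0$, are covered by Theorem~\ref{thm:dense} and Lemma~\ref{lem:upper}. The pairs with $M(f)\le T_0$ and $\gamma\in E_T$ have measure at most $(\log n)^{Cn}X^{-n}\le2^{-n}v_n$, by Proposition~\ref{prop:E}(iii).

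For the remaining pairs $M(f)>T_0$, and exactly one of $\log M(f)$ and $S$ lies in $(\log T,\log T']$. Let $x$ be the distance from $\log M(f)$ to the nearer endpoint of this interval, so that $|S-\log M(f)|\ge x$. By Lemma~\ref{lem:upper}, the $f$ with $x\le n^{-1/6}$ have mass $O(\delta nv_n)$, and each unit range of $x$ has mass $O(nv_n)$. By Proposition~\ref{prop:S}, the pairs with $x>n^{-1/6}$ have measure at most
\[
Cnv_n\Big(n^{-1/6}+n^{-1/2}\sum_{i\ge1}i^{-2}\Big).\qedhere
\]
\end{proof}

By \eqref{fiber}, $\bar\mu(\gamma\in\cG)=(1+O(\delta))\bar\nu(\gamma\in\cG)$. Lemma~\ref{lem:compare} now gives $\mu(W)=\nu(W)+O(\delta nv_n)$, which is the asserted formula.

It remains to treat the non-minimal $g$ with $T\le M(g)\le2T$. Each factors as $g=QG$, where $Q\in L_{r+1}$ and $G$ belongs to one of the families with $n-r$ in place of $n$. Here either $1\le r\le(n+1)/2$, or $r=0$ and $|Q|\ge2$. (If $g\in L_{n-1}$, take $r=1$ and $Q=1$.)

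Suppose first that $r\le n/5$ and $M(G)\ge2T_0$. For fixed $Q$ we have $Y\le M(G)\le2Y$, where $Y=T/M(Q)\ge T_0$. By Lemma~\ref{lem:upper}, these $g$ contribute at most
\[
M(Q)^{-n}Y^{-r}\cdot Cnv_{n-r}\le Cnv_n(C/R)^rM(Q)^{-(n-r)}.
\]
By \eqref{zeta}, the sum over $Q$ and $r\ge1$ is $O(nv_n/R)$. The terms with $r=0$ give $O(nv_n2^{-n})$.

We count the other pairs $(Q,G)$ by \eqref{crude}, with $j=\lceil0.81n\rceil$. Always $Q\in L_j$ and $M(Q)\le2T$. So there are at most $R^j(\log T)^{Cn}$ pairs with $M(G)<2T_0$. If $r>n/5$, then also $zG\in L_j$. Split these pairs into $O(\log^2T)$ dyadic classes $M(Q)\le Y_1$, $M(G)\le Y_2$, with $Y_i\ge1$ and $Y_1Y_2\le8T$. Since $\max\{Y_1,T_0\}\max\{Y_2,T_0\}\le8TT_0$, there are again at most $R^j(\log T)^{Cn}$ pairs. Each has weight at most $T^{-n}$, so the total is at most
\[
n^{-n/2}R^{j-n}(\log T)^{Cn}\le2^{-n}v_n.
\]
This completes the proof.\qed

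\subsection{Proofs of Theorem~\ref{thm:count} and Corollary~\ref{cor:heights}}

For the unweighted count we round coefficients, and we must control $\log M$ to within $o(1/n)$. Put
\[
\kappa=\frac1{\log n},\qquad D(f)=\int\log\Big(1+\frac n{|f|^2}\Big)\dd m.
\]
Call $f\ne0$ \emph{stable} if $nD(f)\le\kappa^4$.

\begin{lemma}\label{lem:round}
Let $f$ be stable, and let $\xi\in\cP_n$ have independent, centered coefficients in $[-1,1]$. If $u=\pm(\xi-p_0)$, then $M(f+u)\le e^{\kappa/n}M(f)$ with probability $1-O(\kappa)$.
\end{lemma}

\begin{proof}
Bounding the logarithm by its tangent at $|f|^2+n$ gives
\[
2\log\frac{M(f+u)}{M(f)}\le D(f)+\int\frac{|u|^2}{|f|^2+n}\dd m+2\Big|\int\psi u\dd m\Big|,\qquad\psi=\frac{\bar f}{|f|^2+n}.
\]
We have $\int|\psi|^2\dd m\le\int(|f|^2+n)^{-1}\dd m\le D(f)/n$, and $\E|u|^2\le n+4$ on $\T$. By Bessel's inequality, $\E|\int\psi u\dd m|\le3\sqrt{D(f)/n}$. So the right side is non-negative with mean $O(\kappa^2/n)$, and Markov's inequality applies.
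\end{proof}

\begin{lemma}\label{lem:small}
For $Y\ge n^{3/2}$, non-real $z$ and $y>0$,
\begin{equation}\label{smallball}
\bar\nu\big(\gamma\in E_Y,\ |f(z)|^2\le y\big)\le Cnv_n\,\frac{ny\log^4Y}{Y^2|\im z|}\max\{1,|z|\}^{4-2n}.
\end{equation}
Moreover,
\begin{equation}\label{Dmean}
\int_{Y\le M\le2Y}\min\{1,nD\}\dd\nu\le Cnv_n\big(Y^{-1}+n^3Y^{-2}\log^6Y\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q$ be the monic quadratic with roots $z,\bar z$. Write $f=QG+l$ with $G\in\cP_{n-2}$ and $l\in\cP_2$. This change of variables preserves volume, and $\{l:|l(z)|^2\le y\}$ has area $\pi y/|\im z|$. For each $l$ and $\gamma$, the Gaussian integral over $G$ is at most $1/\det(QL_{n-2})$. Now \eqref{smallball} follows from Proposition~\ref{prop:E}(iv) and $v_{n-2}\le Cnv_n$.

Let $a=n^2Y^{-2}\log^4Y$, and for $z\in\T$ let $b=a/|\im z|$. By \eqref{smallball}, the integral of $\log(1+n/|f(z)|^2)$ against $\bar\nu$ over $\{Y\le M\le2Y,\ \gamma\in E_Y\}$ is at most
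\[
Cnv_n\int_0^\infty\min\Big\{1,\frac{by}n\Big\}\frac{n\dd y}{y(y+n)}=Cnv_n\big(b\log(1+1/b)+\log(1+b)\big).
\]
The average of this over $z\in\T$ is $O(nv_n\,a\log^2(1/a))$. The pairs with $\gamma\notin E_Y$ have measure $O(nv_n/Y)$. This proves \eqref{Dmean}.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $T\ge\frac12n^2(\log n)^{C_0}$. The number of $g\in\cF$ with $M(g)\le T$ which either are unstable or have $M(g)\le T/2$ is $O(\kappa v_nT^n)$. The same bound holds for the volume of the corresponding subset of $\cP_n$.
\end{lemma}

\begin{proof}
The statement about volume follows from \eqref{Dmean} with $Y=T/2$, since $n^3T^{-2}\log^{10}T\le\kappa^5/n$. By Lemma~\ref{lem:upper} and \eqref{crude}, the number of $g$ with $M(g)\le T/2$ is $O(n2^{-n}v_nT^n)$.

Let $W=\{T/2\le M\le T\}$ and $\chi(\gamma)=1-e^{-\pi n\gamma(\T)}$. By \eqref{laplace},
\[
\int\chi\dd P_f^n=1-e^{-nD(f)/2}.
\]
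This is at most $\min\{1,nD(f)\}$, and it is at least $\kappa^4/4$ if $f$ is unstable. Apply Theorem~\ref{thm:dense} with $T/2$ in place of $T$ and with $\lambda=t$; then $t\lambda/\Lambda\le n^{-3/2}$. When $r_n(t)=0$, the Gaussian sum over $\cF$ is at most $3/2$ times the integral over $\cP_n$. Therefore
\[
\frac{\kappa^4}4\,\mu(g\in W\text{ unstable})\le Cv_nn^{-1/2}+\frac32\int_{\gamma\in E_{T/2}}\chi\dd\bar\nu.
\]
Let $X'=(T/2)/\log^2(T/2)$. By Proposition~\ref{prop:E}(iii), the part of the last integral with $M(f)\le X'/2$ is at most $2^{-n}v_n$. To the rest apply \eqref{Dmean} with $Y=2^{i-1}X'$ for $i\ge0$. The total is at most
\[
Cnv_n\big(n^{-3/2}+n^3T^{-2}\log^{10}T\big)\le C\kappa^5v_n.
\]
Each $g\in W$ has $\mu$-mass at least $T^{-n}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
For $(g,f)\in\cF\times\cP_n$, let $\xi_i$ be the coefficients of $\xi=f-g+p_0$. Give the pair the weight $\prod_i\max\{0,1-|\xi_i|\}$. The marginals of the resulting measure are counting measure and Lebesgue measure. Given either $g$ or $f$, the $\xi_i$ are independent, centered and in $[-1,1]$.

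Let $A(T)$ be the number of $g\in\cF$ with $M(g)\le T$. Lemmas \ref{lem:round} and \ref{lem:stable}, applied given $g$, show that
\[
(1-C\kappa)\big(A(T)-C\kappa v_nT^n\big)\le v_n(e^{\kappa/n}T)^n.
\]
Now apply them given $f$, with $e^{-\kappa/n}T$ in place of $T$. They show that
\begin{equation}\label{pairs}
\text{the pairs with $M(f)\le T$ and $M(g)\le T$ have measure at least }(1-C\kappa)v_nT^n.
\end{equation}
Hence $A(T)=(1+O(\kappa))v_nT^n$.

By Theorem~\ref{thm:weighted}, the number of non-minimal $g$ with $T/2<M(g)\le T$ is at most $Cv_nT^n(n^{3/2}/T+n2^{-n})$. This is absorbed in the error term, as are the $g$ with $M(g)\le T/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heights}]
Take $T=H^d$, and take $n=d+1$, $n=d$ and $n=d-1$ in turn. Each minimal $g$ has $d$ roots. In the first case $g$ and $-g$ have the same roots, and in the third there are two families.
\end{proof}

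\subsection{Proof of Theorem~\ref{thm:roots}}

\begin{lemma}\label{lem:rouche}
Fix a frame. Let $f=f_n$ and $g=g_n$ be jointly defined random Laurent polynomials, and suppose that the zeros of $f\circ\phi_n$ in $\Omega$ converge in distribution. Suppose also that for each compact $K\subset\Omega$,
\begin{equation}\label{close}
\int_K\Big|\frac gf(\phi_n(u))-1\Big|^{1/4}\dd^2u\to0\qquad\text{in probability.}
\end{equation}
Then the zeros of $g\circ\phi_n$ have the same limit.
\end{lemma}

\begin{proof}
By Skorokhod's theorem we may assume that the zeros of $f\circ\phi_n$ converge almost surely, to $\Xi$ say, and that \eqref{close} holds almost surely for an exhausting sequence of compact sets. Near a compact subset of $\Omega\setminus\Xi$, the function $(g/f)\circ\phi_n-1$ is holomorphic for large $n$. The integrand in \eqref{close} is then subharmonic, so this function tends to $0$ uniformly on the subset. Thus $g\circ\phi_n$ eventually has no zeros there. By Rouch\'e's theorem, it has as many zeros as $f\circ\phi_n$ in each small disk about a point of $\Xi$.
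\end{proof}

In each case we couple $g$ with a real polynomial $f$ satisfying \eqref{close}. The direction of $f$ will be within $o(1)$ of that of the Mahler ensemble in total variation. Constants $C_K$ may depend on $K$ and on the frame.

\medskip\noindent{\bf Case (b):} Take $T'=2T$ and $\lambda=R^{1/2}$ in Lemma~\ref{lem:compare}. Draw $\gamma$ from the second marginal of $\bar\nu$, restricted to $\cG$ and normalized. Given $\gamma$, draw $g\in\cF$ with probability proportional to $e^{-\pi\|g\|_\gamma^2}$. By \eqref{fiber} and Lemma~\ref{lem:compare}, the law of $g$ is within $O(\delta)$ of the law in (b).

Write $g=p+y$, so that $y$ is a discrete Gaussian on a coset of $L_n$ in $\cP_n$. Let $\xi\in\cP_n$ be conditionally independent of $y$, with density proportional to $e^{-\pi\|\xi\|_\gamma^2}$. Set
\[
\eta=R^{-1/4},\qquad\tau=\frac\eta{\sqrt{1+\eta^2}},\qquad f=y+\eta\xi.
\]
We have $(\tau\lambda/t)^2\ge R^{1/4}$, and
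\[
\|y\|_\gamma^2+\frac{\|f-y\|_\gamma^2}{\eta^2}=\frac{\|f\|_\gamma^2}{1+\eta^2}+\frac1{\tau^2}\Big\|y-\frac f{1+\eta^2}\Big\|_\gamma^2.
\]
Sum over $y$ using Proposition~\ref{prop:theta}(i). This shows that the conditional density of $f$ is $1+O(\delta)$ times that of $\sqrt{1+\eta^2}\,\xi$. By Lemma~\ref{lem:compare} for $\bar\nu$, the direction of $f$ is within $O(\delta)$ of that of the Mahler ensemble.

Let $z\in\phi_n(K)$. For a suitable $\theta$, the real Gaussian $\re(e^{i\theta}\xi(z))$ has variance $\sigma(z)^2/2\pi$. Hence $\E|\sigma(z)/f(z)|^{1/2}\le C$. Since $g-f=p-\eta\xi$, Lemma~\ref{lem:shift} gives $\E|(g-f)(z)/\sigma(z)|^{1/2}\le C_K\eta^{1/2}$. By the Cauchy--Schwarz inequality,
\[
\E\,|g(z)/f(z)-1|^{1/4}\le C_K\eta^{1/4},
\]
which proves \eqref{close}.

\medskip\noindent{\bf Case (a):} By \eqref{pairs} and Theorem~\ref{thm:count}, we can couple $g$ with a uniform element $f$ of $\{M\le T\}\subset\cP_n$ so that, with probability $1-O(\kappa)$, the coefficients of $f-g+p_0$ lie in $[-1,1]$. In that event
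\[
|g(z)-f(z)|\le C_K\,n\max\{1,|z|\}^{n-2}\qquad(z\in\phi_n(K)).
\]
Rescale $f$ to a polynomial $\tilde f$ whose law is $\nu$ conditioned on $T/2\le M\le T$, and draw $\gamma$ from $P^n_{\tilde f}$. Discard the event that the above bound on the coefficients fails, or $M(f)<T/2$, or $\gamma\notin E_{T/2}$. It has probability $O(\kappa)$, and outside it $|f|\ge|\tilde f|/2$.

In every frame $|\im u|\le C_Kn|\im\phi_n(u)|$ for $u\in K$ and large $n$. So by \eqref{smallball}, the probability that the outcome is retained and that $|g/f-1|^2>x$ at $\phi_n(u)$ is at most
\[
\frac{C_K\beta}{x|\im u|},\qquad\beta=\frac{n^4\log^4T}{T^2}.
\]
On the retained event, the integrand of \eqref{close} therefore has mean at most $C_K(\beta/|\im u|)^{1/8}$. This is integrable over $K$, and $\beta\to0$. Thus \eqref{close} holds, and Lemma~\ref{lem:rouche} completes the proof.\qed

\end{document}
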